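\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}
\title[Constant scalar curvature on blow-ups at many points]{Constant scalar curvature K\"ahler metrics on blow-ups at many points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact K\"ahler manifold of dimension at least two. We prove that the blow-up of $X$ at any sufficiently dense finite set carries a K\"ahler metric of constant scalar curvature. More precisely, every K\"ahler metric on $X$ is a limit of K\"ahler metrics on blow-ups whose scalar curvature is any prescribed function smaller than its own. When this function is constant we also control the K\"ahler class; in particular, every polarized manifold has a K-stable blow-up.
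\end{abstract}

\maketitle

\section{Introduction}

A K\"ahler metric is called {\em cscK} if its scalar curvature is constant. Arezzo and Pacard \cite{AP} proved that, in the absence of holomorphic vector fields, the blow-up of a cscK manifold at finitely many points is again cscK. Their theorem has been extended to manifolds with automorphisms and to more general centres \cite{AP2,DS,BJT}. In these results the original manifold already has a canonical metric, or is on the verge of having one.

A general K\"ahler manifold has no cscK metric. A folklore conjecture, modelled on the theorem of Taubes \cite{Ta} on anti-self-dual metrics, predicts that it acquires one after enough points are blown up. This is known for ruled surfaces, by the solution of a conjecture of LeBrun and Singer \cite{LS} due to Kim, LeBrun and Pontecorvo \cite{KLP}, and for blow-ups of manifolds with nef canonical bundle \cite{SD,So}. For an arbitrary K\"ahler metric, Brown \cite{Br} showed that a point can be blown up with an arbitrarily small change in the scalar curvature. We know of no earlier proof of the conjecture in any dimension greater than two. Here we prove it in all dimensions, with control of both the metric and its class.

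The method comes from the theory of non-degenerate curves. These violate the $h$-principle, but Mostovoy and Sadykov \cite{MS}, using the ``telephone wires'' of Saldanha and Shapiro \cite{SS}, showed that it is restored once one may add small twists. A single Euclidean model is shrunk, transplanted into the manifold and inserted many times along a given curve, and this can be done in compact families. Our twist is the Burns--Simanca metric, inserted at every point of a fine net. Since we must solve an equation rather than satisfy an open condition, we treat the sizes of the twists as unknowns. They absorb the local averages of the error, and what remains can be corrected locally. Dense families of small bubbles were used for other equations by Taubes \cite{Ta}, Donaldson \cite{Do} and Gournay \cite{Go}. Their collective effect resembles the ``strange term'' of Cioranescu and Murat \cite{CM}, and our approximation theorem has a Riemannian counterpart due to Lohkamp \cite{Lo}.

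One reason for the interest in the question is its meaning in birational geometry. By Stoppa's theorem \cite{St}, a polarized cscK manifold with discrete automorphism group is K-stable. Our results therefore imply that every complex projective variety of dimension at least two is birational to a K-stable polarized manifold.

\section{Statement of the results}

Throughout, $X$ is a compact connected K\"ahler manifold of complex dimension $n\geq 2$. The scalar curvature of a K\"ahler metric $\omega$ is $S(\omega)=\tr_\omega\Ric(\omega)$, where $\Ric(\omega)$ represents $2\pi c_1(X)$. For a finite set $P=\{p_j\}\subset X$ we denote by
$$\pi:X_P\to X$$
the blow-up at $P$, and by $E_j$ the exceptional divisor over $p_j$. A K\"ahler class on $X_P$ has the form $\pi^*\Omega-\sum a_j[E_j]$, where $a_j$ is the area of a line in $E_j$.

\begin{theorem}\label{csck}
For any K\"ahler metric on $X$ there is $h>0$ such that $X_P$ admits a cscK metric whenever the finite set $P$ meets every ball of radius $h$.
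\end{theorem}

Thus, if the points of a dense sequence are blown up one after another, all but finitely many of the resulting manifolds are cscK.

\medskip

The metrics are obtained by approximation. Call $P$ an {\em $(h,\Lambda)$-net} if its points are at distance at least $h$ from each other and every point of $X$ is within $\Lambda h$ of $P$. Our main construction gives the following.

\begin{theorem}\label{main}
Let $\omega$ be a K\"ahler metric on $X$, let $\sigma$ be a smooth function with $\sigma<S(\omega)$, and let $\Lambda\geq1$. For all sufficiently small $h$ and every $(h,\Lambda)$-net $P$, there is a K\"ahler metric $\tilde\omega$ on $X_P$ with
$$S(\tilde\omega)=\sigma\circ\pi.$$
As $h\to0$, the spaces $(X_P,\tilde\omega)$ converge to $(X,\omega)$ in the Gromov--Hausdorff sense.

If $(\omega,\sigma)$ varies in a compact family, with nets defined by one fixed metric, then the same nets serve for the whole family and $\tilde\omega$ varies continuously.
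\end{theorem}

Families of data are understood to be continuous in the $C^\infty$ topology, and families of solutions in the $C^2$ topology. Taking $\sigma=0$, we see that every manifold with a K\"ahler metric of positive scalar curvature has scalar-flat K\"ahler blow-ups. By Yau's theorem \cite{Ya} this applies to all Fano manifolds.

For constant scalar curvature the class can be chosen in advance.

\begin{theorem}\label{classes}
Let $\omega$ be a K\"ahler metric on $X$ and let $c<\min S(\omega)$. Consider a sequence of $(h,\Lambda)$-nets $P$, with $\Lambda$ fixed and $h\to0$, whose points carry positive weights $a_j$ such that $\Lambda^{-1}\leq a_j^{n-1}h^{-2n}\leq\Lambda$ and
$$2\pi n(n-1)\sum_j a_j^{n-1}\delta_{p_j}\longrightarrow (S(\omega)-c)\,\omega^n$$
weakly as measures. Then, for all but finitely many terms of the sequence, the class $\pi^*[\omega]-\sum a_j[E_j]$ contains a cscK metric.
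\end{theorem}

\begin{remark}
Blowing up a point with weight $a$ lowers the total scalar curvature $\int S(\omega)\,\omega^n$ by $2\pi n(n-1)a^{n-1}$. This accounts for the constant above, and for the direction of the inequality $\sigma<S(\omega)$.
\end{remark}

\begin{corollary}\label{equal}
Let $\Omega$ be a K\"ahler class on $X$ and let $C$ be sufficiently large. For every sufficiently large integer $m$ there is a set $P$ of $\lceil Cm^{n-1}\rceil$ points such that $m\pi^*\Omega-\sum[E_j]$ contains a cscK metric. If $\Omega=c_1(L)$, then $m\pi^*L-\sum E_j$ is a K-stable polarization of $X_P$.
\end{corollary}

Section~\ref{proof} contains the construction and the proof of Theorem~\ref{main}. The remaining statements are deduced in Section~\ref{last}.

\section{Proof of Theorem~\ref{main}}\label{proof}

\subsection{The blow-up of $\C^n$}

Write $\Delta_\omega=\tr_\omega\ddb$. The derivative of $S$ at $\omega$ in the direction of a closed real $(1,1)$-form $\theta$ is
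$$L_\omega\theta=-\Delta_\omega\tr_\omega\theta-\langle\Ric(\omega),\theta\rangle.$$
For a real function $\varphi$, put $D\varphi=\bar\partial\,\nabla^{1,0}\varphi$. Then \cite[Chapter 4]{Sz}
\begin{equation}\label{lich}
L_\omega(\ddb\varphi)=\operatorname{Re}\bigl(-D^*D\varphi+\langle\partial S(\omega),\partial\varphi\rangle\bigr).
\end{equation}

Let $\omega_0=\ddb|w|^2$ be the flat metric on $\C^n$; we normalize distances so that it gives the Euclidean distance. If $\Delta_0$ is its Laplacian, then $L_{\omega_0}(\ddb\varphi)=-\Delta_0^2\varphi$. Set
$$\Gamma(w)=\log|w|^2\quad(n=2),\qquad \Gamma(w)=-\frac{|w|^{4-2n}}{n-2}\quad(n>2).$$
We have $\Delta_0\Gamma=|w|^{2-2n}$, so $\Gamma$ is a fundamental solution of $-\Delta_0^2$ for the measure
$$d\lambda=\frac{\omega_0^n}{(2\pi)^n n(n-1)}.$$
Convolutions will be taken with respect to $d\lambda$. The function $\Gamma_t(w)=t^{4-2n}\Gamma(w/t)$ differs from $\Gamma$ by a constant, which is zero if $n>2$.

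Let $Y$ be the blow-up of $\C^n$ at the origin, with exceptional divisor $E$. The {\em Burns--Simanca metric} $\eta$ is a scalar-flat K\"ahler metric on $Y$, see \cite{Si} and \cite[Chapter 8]{Sz}. Away from $E$ it equals $\ddb H(\log|w|^2)$, where $x=H'$ is the solution of
$$x'=x-(n-1)x^{2-n}+(n-2)x^{1-n}$$
with $x(-\infty)=1$ and $x(t)\sim e^t$ at $+\infty$. It follows that a line in $E$ has area $2\pi$ and that
\begin{equation}\label{bs}
\eta=\ddb\bigl(|w|^2+\Gamma+\psi\bigr),\qquad \nabla^k\psi=O(|w|^{2-2n-k})\quad\text{as }|w|\to\infty.
\end{equation}

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The form $\ddb(\chi(|w|)\log|w|^2)$ extends across $E$ to a smooth, closed, compactly supported form $\theta_0$ representing $-2\pi[E]$. Let $C^{k,1/2}_\delta(Y)$ be the usual weighted H\"older space of functions that are $O(|w|^\delta)$, with each derivative gaining a factor $|w|^{-1}$.

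\begin{lemma}\label{inner}
For $\delta=7/2-2n$, the map
$$\R\oplus C^{4,1/2}_\delta(Y)\to C^{0,1/2}_{\delta-4}(Y),\qquad (t,\varphi)\mapsto L_\eta(t\theta_0+\ddb\varphi)$$
is an isomorphism.
\end{lemma}

\begin{proof}
The analysis of the operator $A=L_\eta\circ\ddb=-D^*D$ is that of \cite{AP}; we recall what is needed. This operator is elliptic, formally self-adjoint and asymptotic to $-\Delta_0^2$. By the theory of elliptic operators on weighted spaces \cite{LM}, it is Fredholm for non-integral weights, and its indices at the dual weights $\delta$ and $4-2n-\delta=1/2$ are opposite. Their difference is the dimension of the space spanned by the homogeneous biharmonic functions on $\C^n\setminus0$, logarithms allowed, whose degrees lie between the two weights. That space is spanned by $1$ and $\Gamma$. Hence the index at $\delta$ is $-1$.

If $\varphi\in C^{4,1/2}_\delta$ and $A\varphi=0$, integration by parts gives $D\varphi=0$. Then $\nabla^{1,0}\varphi$ is a holomorphic vector field that tends to zero at infinity. It vanishes by the theorems of Hartogs and Liouville, so $\varphi=0$. The image of $A$ thus has codimension one. It consists of functions of integral zero, because $A\varphi$ is the divergence of a field that is $O(|w|^{1/2-2n})$. Finally, since $S(\eta)=0$,
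$$\int_Y (L_\eta\theta_0)\,\eta^n=n(n-1)\int_Y\theta_0\wedge\Ric(\eta)\wedge\eta^{n-2}=-2\pi n(n-1)\int_E\Ric(\eta)\wedge\eta^{n-2}.$$
This is not zero, as $c_1(Y)$ restricts to $n-1$ times the hyperplane class of $E$.
\end{proof}

The term $t\theta_0$ changes the size of the twist. It is what allows a source of non-zero mass to be removed by a solution that decays faster than $\Gamma$.

\subsection{Norms adapted to a net}\label{norms}

With Theorem~\ref{classes} in view, we let the metric on $X$ depend on $h$. Fix a finite atlas on $X$, with charts that extend slightly beyond their domains, and a constant $K\geq1$. We consider data $(h,P,\omega,\sigma,f_j)$ of the following kind:
\begin{itemize}
\item[(i)] $\omega$ is a smooth K\"ahler metric whose coefficient matrices in the atlas are at least $K^{-1}I$ and have $C^{1,3/4}$ norm at most $K$, and $P$ is an $(h,K)$-net for $\omega$;
\item[(ii)] $\sigma$ and the $f_j$ are smooth functions, bounded by $K$ and with gradients bounded by $K/h$, and $S(\omega)=\sigma+\sum f_j$;
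\item[(iii)] $f_j$ is supported within distance $Kh$ of $p_j$, and $\int f_j\,\omega^n\geq h^{2n}/K$.
\end{itemize}
The constants implied by $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $K$ and the atlas, and $h$ is assumed small in terms of these. Put
$$\e=h^{n/(n-1)},\qquad R=|\log h|.$$
Thus $\e^{2n-2}=h^{2n}$ and $h^2\leq\e\ll h$. Any power of $R$ is negligible against a positive power of $h$.

By a polynomial change of degree two in a chart of the atlas, depending continuously on $\omega$, we obtain holomorphic coordinates $z_j$ centred at $p_j$ in which $\omega-\omega_0$ and its first derivatives vanish at the origin. The transition maps between these coordinates have uniformly bounded derivatives of each order. By (i), the matrix $g$ of $\omega$ satisfies $|g-I|\lesssim(Rh)^{7/4}$ for $|z_j|\leq4Rh$. Now apply the interior Schauder estimates, on balls of radius comparable to $h$, first to the first and then to the second of the equations
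$$\Delta_\omega\log\det g=-S(\omega),\qquad \Delta_\omega g_{a\bar b}=\partial_a\partial_{\bar b}\log\det g+g^{-1}*g^{-1}*\partial g*\bar\partial g.$$
By (ii) and (iii), $S(\omega)$ is bounded in $C^{0,1/2}$ at scale $h$. We conclude that $g-I$ is $O((Rh)^{7/4})$ in $C^{2,1/2}$ at scale $h$ for $|z_j|\leq3Rh$.

The balls $\{|z_j|\leq h/3\}$ are disjoint. Put
$$\chi_j=\chi(8|z_j|/h),\qquad r=\sum\chi_j\,(\e^2+|z_j|^2)^{1/2}+\Bigl(1-\sum\chi_j\Bigr)h.$$
Then $\e\leq r\leq h$, and $r$ is comparable to $\e$ plus the distance to $P$. Let $U$ be the complement of the balls $\{|z_j|<\e\}$.

For a function or a $(1,1)$-form $T$ on $X$, define the local norm
$$|T|_k(x)=\sum_{l\leq k}r(x)^l\sup|\partial^lT|+r(x)^{k+1/2}[\partial^kT]_{1/2}.$$
It is computed on the ball of radius $r(x)/100$ about $x$, for the coefficients of $T$ in the coordinates of a nearest point $p_j$. On $X_P$ we use the same definition over $U$. Over $\{|z_j|<\e\}$ we put $w=z_j/\e$ and use the $C^{k,1/2}$ norm on the compact set $\{|w|\leq2\}\subset Y$, applied to $T$ if it is a function and to $\e^{-2}T$ if it is a form. A bound on $|T|_k$ by a sum of powers of $r$ is unaffected, up to a constant, by passing to the coordinates of another nearby point of $P$, and is preserved by $\pi^*$. The previous estimate gives
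\begin{equation}\label{flat}
|\omega-\omega_0|_2\lesssim h^{3/2}\quad\text{for }|z_j|\leq2Rh.
\end{equation}

Call a K\"ahler metric {\em controlled} on a set if, in the charts just used, it is uniformly positive and bounded in $|\cdot|_2$. After rescaling by $r$, the scalar curvature is a smooth function of the $2$-jet of the metric. So for controlled $\omega_1$ and $\omega_2$ we have
\begin{equation}\label{lin}
|L_{\omega_1}\theta|_0\lesssim r^{-2}|\theta|_2,\qquad |L_{\omega_1}\theta-L_{\omega_2}\theta|_0\lesssim r^{-2}|\omega_1-\omega_2|_2\,|\theta|_2.
\end{equation}
The segment from $\omega_1$ to $\omega_2$ is also controlled, and integration along it gives the corresponding Taylor estimates for $S$.

We shall use three weights:
$$b=(\e/r)^{2n-2},\qquad B=b+h^{3/2},\qquad W=r^{-2}(\e/r)^{2n-3/2}.$$
Since $h\leq\e/h\leq\e/r\leq1$, they satisfy
\begin{equation}\label{weights}
h^2\leq b\leq1,\qquad r^{-2}b\leq h^{-1/2}W,\qquad r^{-2}B^2\lesssim\bigl((\e/r)^{3/2}+h^{1/2}\bigr)W\lesssim W.
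\end{equation}
Note also that $W\approx\e^{-2}$ where $r\approx\e$, and $W\approx(\e/h)^{1/2}$ where $r\approx h$. Errors in the scalar curvature will be measured by the norm
$$\|f\|=\sup\frac{|f|_0}{1+W}$$
on $C^{0,1/2}(X_P)$.

\subsection{The proof for an arbitrary $X$}

\begin{proposition}\label{glue}
For data satisfying {\rm(i)--(iii)} with $h$ sufficiently small, there is a K\"ahler metric $\tilde\omega$ on $X_P$ with $S(\tilde\omega)=\sigma\circ\pi$ and the following properties:
\begin{itemize}
\item[(a)] $[\tilde\omega]=\pi^*[\omega]-\sum a_j[E_j]$, where
$$2\pi n(n-1)a_j^{n-1}=(1+O(1/R))\int f_j\,\omega^n;$$
\item[(b)] $\tilde\omega=\omega+O(h)$ outside the balls $\{|z_j|\leq\sqrt{\e h}\}$, and the preimage of each of these balls has diameter $O(\sqrt{\e h})$;
\item[(c)] if $\omega$, $\sigma$ and the $f_j$ vary in a compact family, with $h$, $P$ and $K$ fixed, then $\tilde\omega$ varies continuously.
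\end{itemize}
\end{proposition}

The first step is to solve the linear equation on $X$, allowing poles at the points of $P$. For a function $q_j$ supported near $p_j$, write $m(q_j)=\int q_j\,d\lambda(z_j)$.

\begin{lemma}\label{outer}
Let $q_j$ be functions on $X$, supported in $\{|z_j|\leq4Kh\}$, with $|q_j|_0\lesssim1$. There is a function $v$ on $X$, depending linearly on the $q_j$, such that $|\ddb v|_2\lesssim h^{3/2}$ and the function
$$u=v+\sum m(q_j)\,\chi_j\Gamma_h(z_j)$$
satisfies, on $U$,
$$|\ddb u|_2\lesssim B,\qquad \Bigl|L_\omega(\ddb u)+\sum q_j\Bigr|_0\lesssim\frac{1+W}{R}.$$
\end{lemma}

\begin{proof}
We have $|m(q_j)|\lesssim h^{2n}$. In the coordinates $z_j$, put
$$y_j=m(q_j)\Gamma_h-\Gamma_h*q_j,\qquad u_j=\chi\Bigl(\frac{|z_j|}{Rh}\Bigr)y_j,\qquad v_j=u_j-m(q_j)\chi_j\Gamma_h,$$
and let $v=\sum v_j$, so that $u=\sum u_j$. The source of $y_j$ has total mass zero. The mean value theorem therefore gives
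\begin{equation}\label{tail}
|\nabla^ky_j|\lesssim h^{2n+1}|z_j|^{3-2n-k}\quad\text{for }|z_j|\geq8Kh
\end{equation}
and each fixed $k\geq0$. For $|z_j|\leq9Kh$ we have $|\nabla^2(\Gamma_h*q_j)|\lesssim h^2$, because $\nabla^2\Gamma=O(|z|^{2-2n})$. Subtracting an affine function and applying the Schauder estimates for $\Delta_0^2$ at scale $r$, we improve this to $|\ddb(\Gamma_h*q_j)|_2\lesssim h^2$. Together with \eqref{tail}, this shows that $|\ddb v_j|_2\lesssim h^2$ everywhere.

Each point lies in the supports of $O(R^{2n})$ of the $u_j$. Hence $|\ddb v|_2\lesssim R^{2n}h^2\lesssim h^{3/2}$. On $U$ the pole terms, whose supports are disjoint, contribute $O(b)$. This proves the bound on $\ddb u$, and also gives $\sum|\ddb u_j|_2\lesssim R^{2n}b$ on $U$.

Away from $p_j$ we have $-\Delta_0^2u_j=-q_j+e_j$, where $e_j$ comes from differentiating the cut-off. By \eqref{tail}, $|e_j|_0\lesssim R^{-2n-1}$, so $\sum|e_j|_0\lesssim1/R$. It remains to replace each flat operator by $L_\omega$. By \eqref{flat}, \eqref{lin} and \eqref{weights}, the total error in doing so is
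$$O(r^{-2}h^{3/2}R^{2n}b)=O(hR^{2n}W)=O(W/R).\qedhere$$
\end{proof}

Apply Lemma~\ref{outer} to the functions $f_j$. By (iii) and \eqref{flat}, the masses $m(f_j)$ are positive and comparable to $h^{2n}$. We can therefore define $\e_j\approx\e$ by
$$\e_j^{2n-2}=m(f_j).$$
Let $\eta_j$ be the pull-back of $\e_j^2\eta$ under $w=z_j/\e_j$. By \eqref{bs}, the pole of $u$ at $p_j$ is exactly the leading correction in the potential of $\eta_j$. Define, on $X\setminus P$,
$$\omega_h=\omega+\ddb\Bigl(u+\sum\chi_j\,\e_j^2\,\psi(z_j/\e_j)\Bigr).$$
This is our counterpart of the telephone wire.

\begin{lemma}\label{wire}
The form $\omega_h$ extends to a controlled K\"ahler metric on $X_P$ in the class $\pi^*[\omega]-\sum2\pi\e_j^2[E_j]$. It satisfies
\begin{equation}\label{close}
|\omega_h-\eta_j|_2\lesssim h^{3/2}\ \text{ for }|z_j|\leq h/3,\qquad |\omega_h-\omega|_2\lesssim B\ \text{ on }U,
\end{equation}
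and $\|S(\omega_h)-\sigma\|\lesssim1/R$.
\end{lemma}

\begin{proof}
For $|z_j|\leq h/8$ we have $\omega_h=\eta_j+(\omega-\omega_0)+\ddb v$. The last two terms are smooth on $X$, so $\omega_h$ extends smoothly, with the stated class. On $U$ the terms involving $\psi$ contribute $O((\e/r)^{2n})$ to $|\omega_h-\omega|_2$. The estimates \eqref{close} now follow from \eqref{flat} and Lemma~\ref{outer}, since $B\lesssim h^{3/2}$ where $r\approx h$. They imply that $\omega_h$ is positive and controlled.

Where $r\leq\sqrt{\e h}$, we compare $\omega_h$ with the scalar-flat metric $\eta_j$:
$$|S(\omega_h)-\sigma|_0\lesssim1+r^{-2}h^{3/2}\lesssim h^{3/2}(h/\e)^{n-3/4}\,W\leq h^{1/4}W.$$
Where $r\geq\sqrt{\e h}$, we expand around $\omega$. Since $S(\omega)-\sigma=\sum f_j$, Lemma~\ref{outer} gives
$$|S(\omega_h)-\sigma|_0\lesssim\frac{1+W}{R}+r^{-2}(\e/r)^{2n}+r^{-2}B^2.$$
Here $\e/r\leq(\e/h)^{1/2}$, so by \eqref{weights} the last two terms are $O(W/R)$.
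\end{proof}

Next we construct an approximate right inverse of $L_h=L_{\omega_h}$. Let $\theta_j$ be the pull-back of $\e_j^2\theta_0$ under $w=z_j/\e_j$.

\begin{lemma}\label{inverse}
There is a linear map $G$ that sends $f\in C^{0,1/2}(X_P)$ to a form $Gf=\sum t_j\theta_j+\ddb\varphi$ with
$$|t_j|\lesssim\|f\|,\qquad |Gf|_2\lesssim B\|f\|,\qquad \|L_hGf-f\|\lesssim\|f\|/R.$$
\end{lemma}

\begin{proof}
Assume $\|f\|\leq1$. We first remove the part of $f$ that lies away from the twists. The function $f'=(1-\chi(1/W))f$ is supported where $W\leq1$. So it descends to $X$ and satisfies
$$|f'|_0\lesssim1,\qquad |f-f'|_0\lesssim W.$$
Let $\rho_j$ be the partition of unity obtained by normalizing the functions $\chi(|z_j|/2Kh)$. Apply Lemma~\ref{outer} to $q_j=-\rho_jf'$, and remove the poles of the resulting function $u$ by setting
$$\theta'=\pi^*\ddb\Bigl(u-\sum m(q_j)\,\chi(|z_j|/\e)\,\Gamma_\e(z_j)\Bigr).$$
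For $|z_j|\leq\e$ the function in brackets is $v$ plus a constant. As $|m(q_j)|\lesssim\e^{2n-2}$, we get $|\theta'|_2\lesssim B$ on all of $X_P$.

We claim that the remainder $k=f-L_h\theta'$ satisfies
$$|k|_0\lesssim W+1/R.$$
For $|z_j|\leq3\e$ this holds because both $f$ and $L_h\theta'$ are $O(\e^{-2})$. Elsewhere write
$$k=(f-f')+(f'-L_\omega\ddb u)+(L_\omega-L_h)\theta'.$$
The middle term is bounded by Lemma~\ref{outer}. The last is $O(r^{-2}B^2)=O(W)$, by \eqref{lin}, \eqref{close} and \eqref{weights}.

Now put $k'=\chi(1/(RW))\,k$. Then $|k'|_0\lesssim W$ and $|k-k'|_0\lesssim1/R$. Outside the balls $\{|z_j|\leq h/10\}$ we have $W\lesssim(\e/h)^{1/2}\ll1/R$, so $k'=\sum k_j$ with $k_j$ supported in the $j$th of these balls. Regard $\e_j^2k_j$ as a function on $Y$ by means of $w=z_j/\e_j$. Since $\e^2W=(\e/r)^{2n+1/2}$, it is uniformly bounded in $C^{0,1/2}_{-2n-1/2}(Y)$. Lemma~\ref{inner} provides $t_j$ and $\varphi_j$, uniformly bounded in $\R$ and $C^{4,1/2}_{7/2-2n}(Y)$, such that
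$$L_{\eta_j}\bigl(t_j\theta_j+\e_j^2\,\ddb\varphi_j\bigr)=k_j.$$
Define
$$\theta''=\sum\bigl(t_j\theta_j+\e_j^2\,\ddb(\chi_j\varphi_j)\bigr).$$
Then $|\theta''|_2\lesssim(\e/r)^{2n-3/2}=r^2W\leq b$. For $|z_j|\leq h/10$ we have $L_h\theta''-k'=(L_h-L_{\eta_j})\theta''$, which is $O(h^{3/2}W)$ by \eqref{lin} and \eqref{close}. Elsewhere $|L_h\theta''-k'|_0\lesssim W\lesssim(\e/h)^{1/2}$. Thus $Gf=\theta'+\theta''$ has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{glue}]
Since $B\leq2$, the form $\omega_h+Gf$ is a controlled K\"ahler metric whenever $\|f\|$ is less than a fixed small constant. For such $f$ put
$$\Phi(f)=f+\sigma-S(\omega_h+Gf).$$
The derivative of $\Phi$ at $f$ is
$$(\mathrm{Id}-L_hG)+(L_h-L_{\omega_h+Gf})G.$$
By Lemma~\ref{inverse}, \eqref{lin} and the inequality $r^{-2}B^2\lesssim W$, its norm is $O(1/R+\|f\|)$. By Lemma~\ref{wire}, $\|\Phi(0)\|\leq C_0/R$ for a constant $C_0$. So, for small $h$, the map $\Phi$ sends the ball $\|f\|\leq2C_0/R$ to itself and has Lipschitz constant at most $1/2$ on it. Its fixed point $f$ gives a K\"ahler metric
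$$\tilde\omega=\omega_h+Gf$$
of class $C^{2,1/2}$ with scalar curvature $\sigma\circ\pi$. It is smooth, as one sees by applying Schauder theory alternately to the equation $\Delta_{\tilde\omega}\log\det\tilde g=-\sigma\circ\pi$ and to the Monge--Amp\`ere equation for a local potential.

A line in $E_j$ has area $a_j=2\pi\e_j^2(1+t_j)$, with $t_j=O(1/R)$. The definitions of $\e_j$ and $d\lambda$, together with \eqref{flat}, give (a). Part (b) follows from \eqref{close}: for $r\geq\sqrt{\e h}$ we have $B\lesssim h$, and on the remaining balls $\tilde\omega$ is uniformly equivalent to $\eta_j$.

For (c), observe that the coordinates, the cut-offs, the numbers $\e_j$ and the metric $\omega_h$ depend continuously on the data. The map $G$ is built from these, from convolution with $\Gamma$ and from the fixed inverse in Lemma~\ref{inner}. Hence each iterate $\Phi^l(0)$ is smooth and depends continuously on the data in the $C^\infty$ topology, and so does $G\Phi^l(0)$. These forms converge to $Gf$ in $C^{2,1/2}$, uniformly over the family.
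\end{proof}

To finish the proof of Theorem~\ref{main}, let $\rho_j$ be the partition of unity obtained by normalizing the functions $\chi(\operatorname{dist}(\cdot,p_j)/\Lambda h)$, and take
$$f_j=\rho_j\,(S(\omega)-\sigma).$$
The function $S(\omega)-\sigma$ has a positive lower bound, and so does $\rho_j$ on the ball of radius $h$ about $p_j$. Therefore (i)--(iii) hold with $K$ independent of $h$ and $P$. For a compact family they hold uniformly, after $h$ is divided by a constant. Proposition~\ref{glue} gives the metrics and their continuity.

It remains to compare distances. In either metric, a path of bounded length meets $O(1/h)$ of the balls in (b), since these are at distance at least $h/2$ from each other. Replacing the part of the path between its first and last visits to such a ball costs $O(\sqrt{\e h})$ in the other metric. The rest of the path changes length by a factor $1+O(h)$. So the surjection $\pi$ distorts distances by $O(h+\sqrt{\e/h})$, which tends to zero. \qed

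\section{On the K\"ahler classes of the blow-ups}\label{last}

We begin with Theorem~\ref{csck}. The holomorphic vector fields on $X$ form a finite-dimensional space. By the compactness of its unit sphere, no non-zero field vanishes on an $(h,\Lambda)$-net when $h$ is small. A holomorphic vector field on $X_P$ descends to a field on $X$ that vanishes on $P$. Hence {\em the blow-up at a sufficiently fine net has no non-zero holomorphic vector fields.}

Suppose that $P$ meets every ball of radius $h$. A maximal subset $P'\subset P$ whose points are at least $h$ apart is an $(h,2)$-net. For small $h$, Theorem~\ref{main} with a constant $\sigma<\min S(\omega)$ gives a cscK metric on $X_{P'}$. The theorem of Arezzo and Pacard \cite{AP} says that the blow-up at finitely many points of a compact cscK manifold without non-zero holomorphic vector fields is cscK. Applying it to the points of $P\setminus P'$, we obtain Theorem~\ref{csck}.

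\medskip

In Proposition~\ref{glue} the weights $a_j$ are known only approximately. To prescribe them we shall vary the metric on $X$ within its class. Write $\omega_\varphi=\omega+\ddb\varphi$ and $f=S(\omega)-c>0$.

\begin{lemma}\label{twisted}
For every $\nu$ in a neighbourhood of $f$ in the Sobolev space $W^{-1,8n}$, the equation
\begin{equation}\label{tw}
(S(\omega_\varphi)-c-\tau)\,\omega_\varphi^n=\nu\,\omega^n
\end{equation}
has a solution $(\varphi,\tau)\in W^{3,8n}\times\R$, with $|\tau|\leq1$ and $\omega/2\leq\omega_\varphi\leq2\omega$, that depends continuously on $\nu$. If $\nu$ is smooth then so is $\varphi$, and $\omega_\varphi$ is bounded in $C^{1,3/4}$ in terms of $\sup|\nu|$.
\end{lemma}

\begin{proof}
With $F=\log(\omega_\varphi^n/\omega^n)$ we have
\begin{equation}\label{div}
S(\omega_\varphi)\,\omega_\varphi^n=n\Ric(\omega)\wedge\omega_\varphi^{n-1}-n\,d\bigl(i\bar\partial F\wedge\omega_\varphi^{n-1}\bigr).
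\end{equation}
The space $W^{1,8n}$ is an algebra and embeds in $C^{0,3/4}$. So the left-hand side of \eqref{tw}, divided by $\omega^n$, defines a smooth map from a neighbourhood of zero in $(W^{3,8n}/\R)\times\R$ to $W^{-1,8n}$. Its value at zero is $f$, and its derivative there is
$$(\varphi,\tau)\mapsto A'\varphi-\tau,\qquad A'\varphi=L_\omega(\ddb\varphi)+f\Delta_\omega\varphi.$$
The operator $A'$ is elliptic of index zero. We have $\int A'\varphi\,\omega^n=0$, since the total scalar curvature and the volume depend only on the class. By \eqref{lich},
$$\int\varphi\,A'\varphi\;\omega^n=-\int\bigl(|D\varphi|^2+f|\partial\varphi|^2\bigr)\,\omega^n.$$
As $f>0$, the kernel of $A'$ consists of the constants. The derivative is thus an isomorphism, and the inverse function theorem gives the solution.

If $\nu$ is bounded, \eqref{tw} and \eqref{div} form an elliptic equation for $F$ in divergence form, with $C^{0,3/4}$ coefficients and bounded right-hand side. This bounds $F$ in $C^{1,3/4}$, see \cite[\S8.11]{GT}. Differentiating $\omega_\varphi^n=e^F\omega^n$ once and using the Schauder estimates, we bound $\omega_\varphi$ in $C^{1,3/4}$. For smooth $\nu$, repeating these two steps bounds all derivatives of $\varphi$ in terms of those of $\nu$.
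\end{proof}

\begin{proof}[Proof of Theorem~\ref{classes}]
Put $\mu_j=2\pi n(n-1)a_j^{n-1}$. Choose smooth functions $\beta_j\geq0$, supported within $h/3$ of $p_j$, with $\int\beta_j\,\omega^n=1$, $\beta_j=O(h^{-2n})$ and $d\beta_j=O(h^{-2n-1})$. For $s=(s_j)$ in the cube $Q=[-\delta,\delta]^P$, where $0<\delta<1/2$, set
$$\nu_s=\sum(1+s_j)\mu_j\beta_j.$$
These functions are uniformly bounded, and $\nu_s-\nu_0=O(\delta)$ in the uniform norm. Along our sequence $\nu_0$ converges weakly to $f$. The embedding $L^{8n}\subset W^{-1,8n}$ is compact, so the convergence is strong in $W^{-1,8n}$. We can therefore fix $\delta$ so that Lemma~\ref{twisted} applies to all the $\nu_s$ once $h$ is small.

Let $\omega_s\in[\omega]$ and $\tau_s$ be the resulting solutions. For a fixed net they are continuous in $s$ and bounded in every $C^l$ norm, hence continuous in the $C^\infty$ topology. The data
$$\Bigl(h/2,\ P,\ \omega_s,\ c+\tau_s,\ (1+s_j)\mu_j\beta_j\,\omega^n/\omega_s^n\Bigr)$$
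satisfy (i)--(iii) of Section~\ref{norms}, with $K$ independent of $s$ and of the net. By Proposition~\ref{glue} there is a cscK metric in a class $\pi^*[\omega]-\sum a_j(s)[E_j]$, where the $a_j(s)$ are positive, continuous in $s$, and satisfy
$$(a_j(s)/a_j)^{n-1}=(1+s_j)(1+O(1/R)).$$
The continuous map $Q\to\R^P$ with components
$$1+s_j-(a_j(s)/a_j)^{n-1}$$
is $O(1/R)$ in each coordinate, so for small $h$ it sends $Q$ into itself. By Brouwer's theorem it has a fixed point $s$, and there $a_j(s)=a_j$ for all $j$.
\end{proof}

Finally, we prove Corollary~\ref{equal}. Choose $\omega\in\Omega$ and define $c$ by
$$\int(S(\omega)-c)\,\omega^n=2\pi n(n-1)C.$$
For large $C$ we have $c<\min S(\omega)$, so $(S(\omega)-c)\,\omega^n$ is a smooth positive measure. By a theorem of Gigante and Leopardi \cite{GL}, for every large $N$ the manifold $X$ can be divided into $N$ regions of equal measure, each containing a ball of radius $c_1N^{-1/(2n)}$ and contained in a ball of radius $c_2N^{-1/(2n)}$, with $c_1,c_2>0$ independent of $N$. Take $N=\lceil Cm^{n-1}\rceil$, let $P$ consist of the centres of the inner balls, and put $a_j=1/m$. The hypotheses of Theorem~\ref{classes} hold with $h=c_1N^{-1/(2n)}$, so $m\pi^*\Omega-\sum[E_j]$ contains a cscK metric for all large $m$. If $\Omega=c_1(L)$, the line bundle $m\pi^*L-\sum E_j$ is ample by Kodaira's theorem. Since $X_P$ has no non-zero holomorphic vector fields, this polarization is K-stable by \cite{St}.

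\end{document}
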